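# Proper Agnostic Learning and Projection Pursuit for All Subgaussian Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polynomial regression agnostically learns halfspaces, and functions of a few halfspaces, under every anti-concentrated subgaussian distribution. Its output is not a member of the class. Diakonikolas, Kane, Kontonis, Tzamos and Zarifis asked for a general method that gives *proper* learners under such broad assumptions. The known proper learners with error $\mathrm{opt}+\varepsilon$ rely on Gaussian marginals.

We give such a method, running in polynomial time for every fixed accuracy. More generally, we give an additive polynomial-time approximation scheme for optimizing any Lipschitz loss of a constant number of linear projections of any subgaussian distribution. It also applies to fixed-size ReLU networks, Tukey depth and the max-sliced Wasserstein distance.

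We build on the strategy of Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan: reweight a pseudo-distribution until the unknown direction is a fixed vector plus a residual with Gaussian behavior. Our main tool is a dimension-free central limit theorem for pseudo-distributions. If all bounded quadratic forms have small pseudo-variance, then the projection along a typical sample from *any* subgaussian distribution has Gaussian moments.

## 1 Introduction

A random vector $x\in\mathbb R^d$ is *$\sigma$-subgaussian* if $\mathbb E\exp(\langle x,\theta\rangle^2/\sigma^2)\le2$ for every unit vector $\theta$. The standard Gaussian and the uniform distribution on $\{\pm1\}^d$ are $O(1)$-subgaussian. The property survives mixing and conditioning on events of constant probability, so it implies no independence, convexity or isoperimetry.

We study the problem of fitting a model to such data when the labels $y$ are arbitrary. An *agnostic learner* for a class $\mathcal H$ outputs a hypothesis with error at most $\mathrm{opt}+\varepsilon$, where $\mathrm{opt}$ is the best error in $\mathcal H$. It is *proper* if the hypothesis belongs to $\mathcal H$.

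Polynomial regression [KKMS08] agnostically learns functions of $r$ halfspaces under every anti-concentrated subgaussian distribution, in polynomial time for fixed $r$ and $\varepsilon$ [GKK23, CKKMS24]. It is improper. Diakonikolas, Kane, Kontonis, Tzamos and Zarifis [DKKTZ21] gave a proper learner for one halfspace under the Gaussian distribution. They posed the goal of a general methodology for proper agnostic learning that matches polynomial regression under broad distributional assumptions. Tikhonov and Vasilyan [TV26] recently handled functions of $r$ halfspaces, again for the Gaussian. This leaves the following question.

> *Can a near-optimal halfspace, or function of a few halfspaces, be found in polynomial time under every anti-concentrated subgaussian distribution?*

We show that it can, for every fixed accuracy.

### 1.1 Our Results

We solve a more general problem, which goes back to Friedman and Tukey [FT74]. Let $\mathcal V$ be the set of $r\times d$ matrices with unit rows.

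**Definition 1.1 (Projection pursuit).** A function $f:\mathbb R^r\to\mathbb R$ is *$L$-tame* if $|f(0)|\le L$ and
$$|f(t)-f(t')|\le L(1+\|t\|+\|t'\|)^L\|t-t'\|\quad\text{for all }t,t'.$$
We receive independent samples $(x,y)$. Each label $y$ specifies an $L$-tame function $f_y$ that we can evaluate. The goal is to maximize $\mathbb Ef_y(Vx)$ over $V\in\mathcal V$.

**Theorem 1.2 (Approximation scheme, informal version of Theorem 3.1).** For every $\sigma$-subgaussian $x$ and arbitrary labels, projection pursuit can be solved to additive error $\varepsilon$ in time $d^{O_{\varepsilon,r,L,\sigma}(1)}$.

**Remark 1.3 (Comparison to prior work).** The learners of [DKKTZ21, TV26] search a subspace of constant dimension, outside which the data are essentially independent of the label. Subgaussian data need not have such a subspace. If $y=\pm1$ and $x\sim N(0,(2+y)\mathrm{Id})$, then every direction carries information about $y$. For general anti-concentrated subgaussian marginals we know of no earlier proper learner with error $\mathrm{opt}+\varepsilon$ that runs in even quasi-polynomial time, already for one halfspace.

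**Remark 1.4 (Limitations).** Our exponent is a rapidly growing function of the parameters. We do not match the exponent $\mathrm{poly}(r/\varepsilon)$ of improper regression. Some growth with $1/\varepsilon$ is necessary for statistical query algorithms, even for Gaussians [DKPZ21].

The algorithm rests on the following statement, which appears to be new even for actual distributions.

**Theorem 1.5 (Central limit theorem, informal version of Theorem 4.1).** Let $z$ be pseudo-distributed on the unit sphere, and suppose that all bounded linear and quadratic forms in $z$ have small variance. Let $x$ be any subgaussian vector. Then, for typical $x$, the moments of $\langle x,z\rangle$ are close to those of a Gaussian. The error does not depend on the dimension.

### 1.2 Applications

**Proper agnostic learning.** Our main application answers the question above.

**Theorem 1.6 (Informal version of Theorem 6.1).** Under every anti-concentrated subgaussian distribution, halfspaces, intersections of $r$ halfspaces and arbitrary functions of $r$ halfspaces are properly agnostically learnable in polynomial time for fixed $r$ and $\varepsilon$.

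Without anti-concentration, the same algorithm competes with the best margin error. Some such condition is needed: every finite point set is subgaussian after scaling, and the unrestricted problem is NP-hard [GR06].

**Networks, depth and distances.** Section 7 gives additive approximation schemes for training fixed-size ReLU networks, for Tukey depth and for the max-sliced Wasserstein distance.

**Sharp moment certificates.** Diakonikolas, Hopkins, Pensia and Tiegel [DHPT24] showed that sum-of-squares (SoS) certifies subgaussian moment bounds, with a constant-factor loss in the subgaussian parameter. Theorem 5.2 shows that degree $O_{k,\varepsilon}(\log d)$ certifies the *true value* of $\max_{\|v\|=1}\mathbb E\langle x,v\rangle^k$ up to $\varepsilon$.

### 1.3 Technical Overview

**A fixed part and a Gaussian residual.** To certify anti-concentration, Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan [BKKRV24] reweight a pseudo-distribution over a direction until it is a fixed sparse vector plus a residual that is small or analytically dense. Projections on a dense residual have Gaussian moments, and duality then gives a certificate. We follow this plan.

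Their Gaussian behavior comes from near-independence of the coordinates of $x$, which we lack. We obtain it from the pseudo-distribution instead. We reweight by quadratic forms until all of them are concentrated, and call the result *thin*. Its mean is the fixed part. The residual has covariance of small operator norm, so it is spread out in every basis.

**Why the residual is Gaussian.** The deviation from Gaussian moments is a multilinear form $W(x,\dots,x)$. We estimate the vector $W(x,\dots,x,\cdot)$ without bias from very noisy copies of $x$. Thinness keeps the variance of this estimate under control. The noisy copies carry little information about $x$, and a subgaussian vector cannot correlate with anything that carries little information about it. Hence $W(x,\dots,x)$ is small.

This argument runs at each scale of the spectrum of the pseudo-covariance. Grouping the scales into a bounded number of blocks removes all dependence on the dimension.

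**From logarithmic degree to polynomial time.** An entropy argument gives thinness after $O(\log d)$ reweightings, which would cost quasi-polynomial time. Instead, we keep a guess $\rho$ for the second moment matrix of the optimum and solve a constant-degree program. Either its solution is thin and nearly optimal, or its dual gives a random quadratic form that improves $\rho$ with constant probability. Only $O(\log d)$ improvements are possible, so a run succeeds with inverse-polynomial probability.

### 1.4 Related work

Under log-concave marginals, proper learning of one halfspace with error $O(\mathrm{opt})+\varepsilon$ is known [ABL17, Zhe26]. A boosting-based learner achieves $(1+c)\,\mathrm{opt}+\varepsilon$ for multi-index models, using isoperimetry [DKM26]. Proper margin learning is classical when $\|x\|\le1$ [BS00], whereas our data may have norm $\sqrt d$. For Tukey depth, sampling random directions takes exponential time [BLO23]. For the max-sliced distance, [NSGK22] analyze local optimization. If only a constant number of moments are subgaussian, approximating the largest fourth moment is hard under the small-set expansion hypothesis (see the discussion in [DHPT24]).

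For actual distributions and Gaussian $x$, Theorem 1.5 is the phenomenon found by Sudakov [Sud78] and Diaconis and Freedman [DF84].

Several of our tools come from earlier work. Reweighting and Gaussian rounding were developed in [BKS14, BKS17]. The entropy argument follows Brandão and Harrow [BH13]. The noisy copies adapt the subsampling argument of Katz and Trevisan for locally decodable codes [KT00]. The algorithm uses matrix multiplicative weights [AK07] and the relaxation behind the noncommutative Grothendieck inequality [NRV13]. Guessing a short sequence of updates is close in spirit to the covering nets of [BH15].

**Organization of the paper.** Section 2 collects preliminaries and Section 3 gives the algorithm. Section 4 proves the central limit theorem. Section 5 treats reweighting and certificates. Sections 6 and 7 contain the applications.

## 2 Preliminaries

For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_1$ is the trace norm, and $\langle A,B\rangle=\operatorname{tr}(A^\top B)$. On complex vectors, $\langle\cdot,\cdot\rangle$ is bilinear and $\|\cdot\|$ is the Hermitian norm. Logarithms are natural, $d\ge2$, and $\varepsilon,\eta\in(0,1)$. As is customary, we describe algorithms in real arithmetic.

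### 2.1 The sum-of-squares framework

A degree-$D$ *pseudo-distribution* $\mu$ is given by a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$, with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$. It satisfies the constraint $g=0$ if $\tilde{\mathbb E}[gh]=0$ whenever $\deg(gh)\le D$. We write $\widetilde{\operatorname{Var}}f=\tilde{\mathbb E}(f-\tilde{\mathbb E}f)^2$.

The Cauchy–Schwarz inequality $|\tilde{\mathbb E}fg|^2\le\tilde{\mathbb E}|f|^2\,\tilde{\mathbb E}|g|^2$ holds for complex polynomials of degree at most $D/2$. It remains true when the coefficients are random and we also average over them.

We identify $V\in\mathcal V$ with the unit vector $z=\operatorname{vec}(V)/\sqrt r\in\mathbb R^n$, where $n=rd$. A pseudo-distribution *on $\mathcal V$* satisfies $\|v_i\|^2=1$ for each row $v_i$.

**Fact 2.1 (Duality [JH16]).** Let $D$ be even. If $\tilde{\mathbb E}F\le c$ for all degree-$D$ pseudo-distributions on $\mathcal V$, then for every $\varepsilon>0$ the inequality $F\le c+\varepsilon$ has a degree-$D$ SoS proof from the constraints of $\mathcal V$.

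### 2.2 Reweighting and thinness

If $q$ is a sum of squares modulo the constraints and $\tilde{\mathbb E}q>0$, then $f\mapsto\tilde{\mathbb E}[qf]/\tilde{\mathbb E}q$ is the *reweighting* by $q$. It is a pseudo-distribution of degree $D-\deg q$ with the same constraints.

Put $\bar z=(1,z)/\sqrt2$ and $\Psi=\bar z\bar z^\top$, so that $\operatorname{tr}\Psi=1$ on the sphere.

**Definition 2.2.** A pseudo-distribution on the unit sphere is *$\eta$-thin* if $\widetilde{\operatorname{Var}}\langle A,\Psi\rangle\le\eta^2$ for every symmetric $A$ with $\|A\|\le1$.

### 2.3 Distributions

If $x$ is $1$-subgaussian, then $\mathbb E\langle x,\theta\rangle^{2j}\le j!$ for unit $\theta$, and the image of $x$ under any contraction is $1$-subgaussian. A standard Gaussian is $2$-subgaussian.

**Fact 2.3 ([DHPT24]).** There is an absolute constant $C$ such that, for every $1$-subgaussian $x$ and every $j\ge1$, the polynomial $(Cj)^j\|u\|^{2j}-\mathbb E\langle x,u\rangle^{2j}$ is a sum of squares in $u$.

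The cited theorem concerns centered vectors. We apply it to $x$ times an independent random sign.

**Lemma 2.4.** If $x$ is symmetric and $1$-subgaussian, then $\mathbb E\|\mathbb E[x\mid Y]\|^2\le2I(x;Y)$ for every random variable $Y$, where $I$ denotes mutual information.

*Proof.* Since $(2j)!\ge2^j(j!)^2$, we have
$$\mathbb Ee^{\langle\theta,x\rangle}\le\sum_j\|\theta\|^{2j}\frac{j!}{(2j)!}\le e^{\|\theta\|^2/2}.$$
By the Donsker–Varadhan inequality, every law $\nu$ satisfies $\langle\theta,\mathbb E_\nu x\rangle\le\mathrm{KL}(\nu\,\|\,\mathrm{law}(x))+\|\theta\|^2/2$. Take $\nu$ to be the law of $x$ given $Y$, take $\theta=\mathbb E_\nu x$, and average over $Y$. ∎

### 2.4 Polynomial approximation

**Lemma 2.5.** For all $\varepsilon,r,L$ there is a finite list of polynomials with the following property. For every $L$-tame $f$, a constant number of evaluations of $f$ suffice to select a listed $q$ with $|f(t)-q(t)|\le\varepsilon e^{\|t\|^2/r}$ for all $t\in\mathbb R^r$.

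*Proof.* Let $\omega(t)=e^{-\|t\|^2/r}$. The functions $f\omega$ are uniformly bounded, uniformly Lipschitz, and vanish uniformly at infinity. They therefore form a totally bounded subset of $C_0(\mathbb R^r)$.

Polynomial multiples of $\omega$ are dense in $C_0(\mathbb R^r)$. Indeed, if a finite signed measure $\nu$ annihilates them, then the Fourier transform of $\omega\nu$ is entire and all its derivatives vanish at $0$, so $\nu=0$.

Choose finitely many polynomials $q$ so that every $f\omega$ is within $\varepsilon/2$ of some $q\omega$. All differences $(f-q)\omega$ share a Lipschitz constant and a rate of decay. Their sup norms are thus determined up to $\varepsilon/4$ by their values on a fixed finite set. Select the $q$ with the smallest estimate. ∎

## 3 The projection pursuit algorithm

**Theorem 3.1.** Let $x$ be $\sigma$-subgaussian and let every $f_y$ be $L$-tame. There is an algorithm using $d^{O_{\varepsilon,r,L,\sigma}(1)}$ samples and time that, with probability at least $0.99$, outputs $V\in\mathcal V$ with
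$$\mathbb Ef_y(Vx)\ge\max_{V'\in\mathcal V}\mathbb Ef_y(V'x)-\varepsilon.$$

We isolate two lemmas, deduce the theorem, and then prove the lemmas.

A *$(k,M)$-objective* is a polynomial
$$F(V)=\sum_{|\alpha|\le k}\mathbb E\big[c_\alpha\,(Vx)^\alpha\big],$$
where $x$ is $1$-subgaussian and the random coefficients $c_\alpha\in[-M,M]$ may depend on $x$ arbitrarily. Let $D=D(k)\ge2k$ be the even degree from Theorem 4.1. The *Gaussian rounding* of a pseudo-distribution on $\mathcal V$ samples a Gaussian matrix with the same first and second moments and normalizes its rows.

**Lemma 3.2 (Rounding).** There is $C_0=C_0(k,M,r)$ such that the following hold for every $(k,M)$-objective $F$ and every degree-$D$ pseudo-distribution $\mu$ on $\mathcal V$.

1. $|\tilde{\mathbb E}F|\le C_0$.
2. If $\mu$ is $\eta$-thin, its Gaussian rounding $\hat V$ satisfies $|\mathbb EF(\hat V)-\tilde{\mathbb E}F|\le C_0\,\eta^{1/(36k)}$.

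Call a centered Gaussian symmetric $(n+1)\times(n+1)$ matrix $G$ *admissible* if $\mathbb EG^2\preceq\mathrm{Id}$. Let $\operatorname{clip}$ truncate the eigenvalues of a symmetric matrix to $[-1,1]$.

> **Algorithm 1 (Finding a thin pseudo-distribution).**
>
> **Input:** $\varepsilon$, $\eta$, and a polynomial $Q$ with $|\tilde{\mathbb E}Q|\le C_1$ for all degree-$D$ pseudo-distributions on $\mathcal V$.
>
> **Operation:** Set $\Lambda=(2C_1+2)/\eta^2$, $\beta=\sqrt{\varepsilon/\Lambda}$, $\kappa=\beta^2/16$ and $T=\lfloor\kappa^{-2}\log(n+1)\rfloor+1$. For $\ell=1,\dots,T$:
>
> 1. Let $\rho_\ell$ be $\exp(\kappa\sum_{i<\ell}A_i)$, normalized to have trace $1$.
> 2. For a degree-$D$ pseudo-distribution $\mu$ on $\mathcal V$ and an admissible $G$, put
> $$\varphi(\mu,G)=\tilde{\mathbb E}_\mu Q-\Lambda\,\mathbb E_G\tilde{\mathbb E}_\mu\langle G,\Psi-\rho_\ell\rangle^2.$$
> Find $\mu_\ell$ and the law of an admissible $G_\ell$ such that $\varphi(\mu,G_\ell)\le\varphi(\mu_\ell,G)+\varepsilon$ for all $\mu$ and $G$.
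> 3. Sample $G_\ell$ and set $A_\ell=\operatorname{clip}(\beta G_\ell/2)$.
>
> **Output:** $\mu_1,\dots,\mu_T$.

The function $\varphi$ is affine in the moments of $\mu$ and affine in the covariance of $G$. Both range over explicit bounded spectrahedra of size $n^{O(D)}$. Step 2 is therefore an approximate saddle point computation, which takes polynomial time by the ellipsoid method [GLS81].

**Lemma 3.3 (Search).** With probability at least $(\kappa/2)^T$, some $\mu_\ell$ is $\eta$-thin and satisfies $\tilde{\mathbb E}_{\mu_\ell}Q\ge\max_{\mathcal V}Q-2\varepsilon$.

*Proof of Theorem 3.1.* Rescale so that $\sigma=1$, changing $L$ accordingly. Let $q_y$ approximate $f_y$ as in Lemma 2.5, and put $F(V)=\mathbb Eq_y(Vx)$. This is a $(k,M)$-objective, with $k$ and $M$ independent of $d$. By convexity,
$$\mathbb Ee^{\|Vx\|^2/r}\le\frac1r\sum_i\mathbb Ee^{\langle v_i,x\rangle^2}\le2.$$
Hence $|F(V)-\mathbb Ef_y(Vx)|\le2\varepsilon$ on $\mathcal V$.

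Let $Q(V)$ be the average of $q_y(Vx)$ over $N$ samples. As a polynomial in $V$, $q_y(Vx)$ has at most $(n+1)^k$ coefficients, each of bounded variance. For $N=d^{O(1)}$, with probability $0.999$ the coefficients of $Q-F$ have absolute sum at most $\varepsilon$. Every monomial of degree at most $k$ has pseudo-expectation in $[-1,1]$. So $|\tilde{\mathbb E}Q-\tilde{\mathbb E}F|\le\varepsilon$ for all degree-$D$ pseudo-distributions on $\mathcal V$, including point masses.

Choose $\eta$ with $C_0\eta^{1/(36k)}\le\varepsilon$. Run Algorithm 1 with $C_1=C_0+1$, and round every $\mu_\ell$. If $\mu_\ell$ is as in Lemma 3.3, then
$$\mathbb EF(\hat V)\ge\tilde{\mathbb E}_{\mu_\ell}Q-2\varepsilon\ge\max Q-4\varepsilon\ge\max F-5\varepsilon.$$
By Markov's inequality, $F(\hat V)\ge\max F-10\varepsilon$ with probability at least $1/2$.

Since $\kappa$ does not depend on $d$, we have $(\kappa/2)^T=d^{-O(1)}$. Repeat the run $d^{O(1)}$ times and output the rounded matrix with the largest value of $Q$. With probability $0.99$ it is $12\varepsilon$-optimal for $F$, and hence $16\varepsilon$-optimal for the original problem. Rescale $\varepsilon$. ∎

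### 3.1 Rounding thin pseudo-distributions

*Proof of Lemma 3.2.* Each monomial $t^\alpha$ on $\mathbb R^r$ is a fixed linear combination of powers $\langle\theta,t\rangle^{|\alpha|}$ with unit $\theta$. Also $\langle\theta,Vx\rangle=\sqrt r\langle\theta\otimes x,z\rangle$, and $\theta\otimes x$ is $1$-subgaussian. So $F$ is a sum of a bounded number of terms $\mathbb E[c\,\langle x',z\rangle^j]$, with $c$ bounded, $j\le k$ and $x'$ being $1$-subgaussian. Part 1 follows from Cauchy–Schwarz and Fact 2.3.

Let $V'$ be the Gaussian matrix before normalization. Theorem 4.1, applied to each term, gives $|\mathbb EF(V')-\tilde{\mathbb E}F|\le C\eta^{1/(36k)}$.

By Lemma 4.2, the pseudo-covariance $\Sigma$ of $z$ has $\|\Sigma\|\le\eta^2$ and $\operatorname{tr}\Sigma\le1$. Each $\|v_i'\|^2$ thus has mean $1$ and variance at most $r^2(4\|\Sigma\|+2\operatorname{tr}\Sigma^2)\le6r^2\eta^2$. Since $\|v_i'-\hat v_i\|\le|\|v_i'\|^2-1|$, we get $\mathbb E\|V'-\hat V\|_F^2\le6r^3\eta^2$.

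Finally, the moment bounds on $x$ give $|F(V')-F(\hat V)|\le C(1+\|V'\|_F)^k\|V'-\hat V\|_F$. By Cauchy–Schwarz, this has expectation $O(\eta)$. ∎

### 3.2 Finding thin pseudo-distributions

*Proof of Lemma 3.3.* Fix a maximizer $V^*$ of $Q$, with matrix $\Psi^*$, and put $\Delta_\ell=\Psi^*-\rho_\ell$. Call round $\ell$ *good* if $\mathbb E_{G_\ell}\langle G_\ell,\Delta_\ell\rangle^2\le\beta^2$.

**A good round gives the conclusion.** Take $\mu$ in Step 2 to be the point mass at $V^*$. Since $\Lambda\beta^2=\varepsilon$, every admissible $G$ satisfies $\varphi(\mu_\ell,G)\ge Q(V^*)-2\varepsilon$. The choice $G=0$ gives the bound on $\tilde{\mathbb E}_{\mu_\ell}Q$. The choice $G=gA$, with $g\sim N(0,1)$ and $\|A\|\le1$, gives
$$\widetilde{\operatorname{Var}}_{\mu_\ell}\langle A,\Psi\rangle\le\tilde{\mathbb E}_{\mu_\ell}\langle A,\Psi-\rho_\ell\rangle^2\le(2C_1+2\varepsilon)/\Lambda\le\eta^2.$$

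**Any other round makes progress with constant probability.** Condition on the past, suppose that round $\ell$ is not good, and put $X=\beta G_\ell/2$. The variable $\langle X,\Delta_\ell\rangle$ is Gaussian, so
$$\mathbb E|\langle X,\Delta_\ell\rangle|\ge\sqrt{2/\pi}\,\beta^2/2\ge3\beta^2/8.$$
We have $\pm(X-\operatorname{clip}X)\preceq X^2/4$. Therefore
$$\mathbb E|\langle X-A_\ell,\Delta_\ell\rangle|\le\tfrac14\langle\mathbb EX^2,\Psi^*+\rho_\ell\rangle\le\beta^2/8.$$
It follows that $\mathbb E|\langle A_\ell,\Delta_\ell\rangle|\ge\beta^2/4=4\kappa$. The variable $\langle A_\ell,\Delta_\ell\rangle$ is symmetric and bounded by $2$. So it is at least $2\kappa$ with probability at least $\kappa/2$. In that case we say that the round *makes progress*.

**Not every round can make progress.** Let $Z_\ell=\operatorname{tr}\exp(\kappa\sum_{i\le\ell}A_i)$. The Golden–Thompson inequality and the bound $e^{\kappa A_\ell}\preceq(1+\kappa^2)\mathrm{Id}+\kappa A_\ell$ give
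$$\log Z_\ell\le\log Z_{\ell-1}+\kappa\langle A_\ell,\rho_\ell\rangle+\kappa^2.$$
Also $Z_0=n+1$ and $\log Z_T\ge\kappa\sum_\ell\langle A_\ell,\Psi^*\rangle$. Hence
$$\kappa\sum_\ell\langle A_\ell,\Delta_\ell\rangle\le\log(n+1)+\kappa^2T<2\kappa^2T.$$

With probability at least $(\kappa/2)^T$, every round is good or makes progress. On this event, some round is good. ∎

## 4 Gaussian moments along subgaussian directions

**Theorem 4.1.** For every $k$ there are $D(k)$ and $C_k$ with the following property. Let $\mu$ be an $\eta$-thin pseudo-distribution of degree $D(k)$ on the unit sphere of $\mathbb R^n$, with mean $m$ and covariance $\Sigma$. Then every $1$-subgaussian $x\in\mathbb R^n$ satisfies
$$\mathbb E_x\Big|\tilde{\mathbb E}\langle x,z\rangle^k-\mathbb E_{z'\sim N(m,\Sigma)}\langle x,z'\rangle^k\Big|\le C_k\,\eta^{1/(36k)}.$$

The left side vanishes for $k\le2$, so assume $k\ge3$. In this section, $C$ denotes constants that depend only on $k$. Every polynomial below has degree bounded in terms of $k$, and we take $D(k)$ even, increasing in $k$, and large enough for all of them.

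The proof has three steps.

- Section 4.1 encodes the deviation from Gaussian moments in a multilinear form $W$ and bounds its matrix slices.
- Section 4.2 bounds $W$ on subgaussian arguments, using noisy copies of $x$.
- Section 4.3 sums over the spectrum of $\Sigma$.

### 4.1 The residual and its matrix slices

Let $u=z-m$, let $\gamma\sim N(0,\Sigma)$ be independent of everything else, and put $w=u+i\gamma$. From now on $\tilde{\mathbb E}$ includes the average over $\gamma$. Define the symmetric multilinear form
$$W(\zeta_1,\dots,\zeta_k)=\tilde{\mathbb E}\prod_{j=1}^k\langle\zeta_j,w\rangle.$$
It is real on real arguments, because replacing $\gamma$ by $-\gamma$ conjugates $w$.

**Lemma 4.2.** We have $\|\Sigma\|\le\eta^2$, $\operatorname{tr}\Sigma\le1$, and $\tilde{\mathbb E}|\langle a,w\rangle|^2=2a^\top\Sigma a$ for real $a$. For every real symmetric $A$ with $\|A\|\le1$ and every orthogonal projection $\Pi$,
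$$\tilde{\mathbb E}|w^\top Aw|^2\le(8\eta)^2,\qquad\widetilde{\operatorname{Var}}\|\Pi w\|^2\le(8\eta)^2.$$

*Proof.* Thinness gives $\widetilde{\operatorname{Var}}\langle a,z\rangle\le\eta^2$ for unit $a$, and $\widetilde{\operatorname{Var}}(z^\top Az)\le4\eta^2$. The first bound says that $\|\Sigma\|\le\eta^2$. The trace bound and the identity are immediate.

Up to an additive constant, $u^\top Au=z^\top Az-2\langle Am,z\rangle$, and $\|m\|\le1$. So $u^\top Au$ has standard deviation at most $4\eta$. Also $\operatorname{Var}(\gamma^\top A\gamma)=2\operatorname{tr}(A\Sigma A\Sigma)\le2\eta^2$ and $\tilde{\mathbb E}(u^\top A\gamma)^2=\operatorname{tr}(A\Sigma A\Sigma)\le\eta^2$. The forms $u^\top Au$ and $\gamma^\top A\gamma$ have the same mean. Now apply the triangle inequality to
$$w^\top Aw=u^\top Au-\gamma^\top A\gamma+2i\,u^\top A\gamma,\qquad\|\Pi w\|^2=u^\top\Pi u+\gamma^\top\Pi\gamma.\qquad∎$$

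**Lemma 4.3.** Let $\zeta_1,\zeta_2,\dots$ be $2$-subgaussian vectors, arbitrarily dependent on each other but independent of $\gamma$. For every orthogonal projection $\Pi$ and every $j\le C$,
$$\mathbb E\tilde{\mathbb E}|\langle\zeta_1,\Pi w\rangle|^{2j}\le C\,\tilde{\mathbb E}\|\Pi w\|^{2j}\le C.$$
If $h$ is a product of at most $C$ factors, each of the form $\langle\zeta_j,w\rangle$, $\overline{\langle\zeta_j,w\rangle}$ or $\|\Pi w\|^2$, then $\mathbb E\tilde{\mathbb E}|h|^2\le C$.

*Proof.* The binary form $2^j(a^{2j}+b^{2j})-(a^2+b^2)^j$ is nonnegative, hence a sum of squares. Apply this with $a=\langle\zeta_1,\Pi u\rangle$ and $b=\langle\zeta_1,\Pi\gamma\rangle$, and use Fact 2.3. This gives the first inequality.

The polynomial $4-\|\Pi u\|^2$ is a sum of squares modulo $\|z\|^2=1$, so $\tilde{\mathbb E}\|\Pi u\|^{2j}\le4^j$. The moments of $\|\gamma\|$ are bounded because $\operatorname{tr}\Sigma\le1$. This gives the second inequality.

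The last claim follows by separating the factors with repeated Cauchy–Schwarz. ∎

If $\Sigma a=0$, then Cauchy–Schwarz shows that $W$ vanishes when any argument equals $a$. We may therefore project all vectors onto the range of $\Sigma$ and assume that $\Sigma$ is diagonal, with entries $\nu_a>0$. For a real symmetric matrix $E$, define
$$\|E\|_\Sigma^2=\sum_{a,b}\frac{E_{ab}^2}{\nu_a+\nu_b}.$$
Up to scaling, this is the Bures metric at $\Sigma$.

**Lemma 4.4 (Slices are small).** For $\zeta_1,\dots,\zeta_{k-2}$ as in Lemma 4.3,
$$\mathbb E\,\|W(\zeta_1,\dots,\zeta_{k-2},\cdot,\cdot)\|_\Sigma^2\le C\eta^{2/3}.$$

*Proof.* Fix the $\zeta_j$, and put $h=\prod_j\langle\zeta_j,w\rangle$ and $E=\tilde{\mathbb E}[h\,ww^\top]$. Let $A_{ab}=E_{ab}/(\nu_a+\nu_b)$. Then $E=\Sigma A+A\Sigma$ and $\|E\|_\Sigma^2=\langle A,E\rangle$.

Let $\theta$ range over an orthonormal eigenbasis of $A$. Put
$$e_\theta=\theta^\top E\theta=\tilde{\mathbb E}\big[h\langle\theta,w\rangle^2\big],\qquad\pi_\theta=2\theta^\top\Sigma\theta=\tilde{\mathbb E}|\langle\theta,w\rangle|^2.$$
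The eigenvalue of $A$ at $\theta$ is $e_\theta/\pi_\theta$. By Hölder's inequality,
$$\|E\|_\Sigma^2=\sum_\theta\frac{e_\theta^2}{\pi_\theta}\le\Big(\sum_\theta|e_\theta|\Big)^{2/3}\Big(\sum_\theta\frac{e_\theta^4}{\pi_\theta^3}\Big)^{1/3}.$$

For the first sum, let $A'=\sum_\theta\operatorname{sign}(e_\theta)\theta\theta^\top$. Lemma 4.2 gives
$$\sum_\theta|e_\theta|=\tilde{\mathbb E}[h\,w^\top A'w]\le8\eta\,(\tilde{\mathbb E}|h|^2)^{1/2}.$$

For the second sum, two applications of Cauchy–Schwarz give
$$e_\theta^4\le\pi_\theta^2\big(\tilde{\mathbb E}[|h|^2|\langle\theta,w\rangle|^2]\big)^2\le\pi_\theta^3\,\tilde{\mathbb E}\big[|h|^4|\langle\theta,w\rangle|^2\big].$$

Therefore $\|E\|_\Sigma^2\le(8\eta)^{2/3}(\tilde{\mathbb E}|h|^2)^{1/3}(\tilde{\mathbb E}[|h|^4\|w\|^2])^{1/3}$. Average over the $\zeta_j$, using Hölder's inequality and Lemma 4.3. ∎

### 4.2 Estimating from noisy copies

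For each *scale* $s=0,1,2,\dots$, put $\lambda_s=\eta^22^{-s}$. Let $\Pi_s$ project onto the coordinates with $\nu_a\in(\lambda_s/2,\lambda_s]$, and let $d_s$ be its rank. Then
$$\sum_s\lambda_s=2\eta^2,\qquad\sum_s\lambda_sd_s\le2.\tag{1}$$
For a set $J$ of scales, write $\Pi_J=\sum_{s\in J}\Pi_s$. Define $\Pi_{\le s}$ and $\Pi_{\ge s}$ in the same way.

**Lemma 4.5 (Key lemma).** Let $x$ be symmetric and $1$-subgaussian, and let $\mathcal S$ be a finite set of scales. Suppose that:

- $J_1,\dots,J_{k-2}$ are subsets of $\{0,\dots,\min\mathcal S\}$;
- the sets $K_s\subseteq\{0,\dots,s\}$, for $s\in\mathcal S$, are pairwise disjoint;
- the matrices $R_s$, for $s\in\mathcal S$, satisfy $R_s=\Pi_{\ge s}R_s$ and $\|R_s\|\le2$.

Then
$$\sum_{s\in\mathcal S}\mathbb E\big|W(\Pi_{J_1}x,\dots,\Pi_{J_{k-2}}x,\Pi_{K_s}x,R_sx)\big|\le C\eta^{1/(6k)}.$$

*Proof.* Let $X_s$ be the value of $W$ in the $s$-th summand, and let $\chi_s\in\{\pm1\}$ be its sign. Write $P_{s,j}=\Pi_{J_j}$ for $j\le k-2$, and $P_{s,k-1}=\Pi_{K_s}$.

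Let $p=\eta^{2/(3k)}$, and let $g_1,\dots,g_{k-1}$ be fresh independent standard Gaussian vectors. Define
$$N_s=\sum_{s'\le s}\Big(\frac{\lambda_s}{p\lambda_{s'}}\Big)^{1/2}\Pi_{s'},\qquad Y_{s,j}=\Pi_{\le s}x+N_sg_j,$$
$$a_s=\Pi_{\ge s}\,W(P_{s,1}Y_{s,1},\dots,P_{s,k-1}Y_{s,k-1},\cdot).$$

By multilinearity, $\mathbb E[\langle R_sx,a_s\rangle\mid x]=X_s$. Since $\chi_s$ is a function of $x$, it follows that $\mathbb E|X_s|=\mathbb E[\chi_s\langle R_sx,a_s\rangle]$.

Both $\chi_s$ and $a_s$ are functions of $Y_s=(\chi_s,Y_{s,1},\dots,Y_{s,k-1})$. So in the last expectation we may replace $R_sx$ by $R_s\mathbb E[x\mid Y_s]$. Lemma 2.4 and Cauchy–Schwarz give
$$\sum_s\mathbb E|X_s|\le2\Big(2\sum_s\lambda_sI(x;Y_s)\Big)^{1/2}\Big(\sum_s\frac{\mathbb E\|a_s\|^2}{\lambda_s}\Big)^{1/2}.\tag{2}$$
We show that the first sum on the right is at most $C\sqrt p$ and the second is at most $C$. This proves the lemma, because $p^{1/4}=\eta^{1/(6k)}$.

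**The information is small.** A coordinate of $Y_{s,j}$ at scale $s'$ is the output of a Gaussian channel with signal-to-noise ratio at most $p2^{s-s'}$. These outputs are independent given $x$. The Gaussian capacity bound and $\log(1+t)\le\sqrt t$ give
$$I(x;Y_s)\le\log2+\frac k2\sum_{s'\le s}d_{s'}\sqrt{p\,2^{s-s'}}.$$
By (1),
$$\sum_s\lambda_sI(x;Y_s)\le2\eta^2+\frac k2\sqrt p\sum_{s'}\lambda_{s'}d_{s'}\sum_{j\ge0}2^{-j/2}\le C\sqrt p.$$

It remains to bound the second sum in (2). Expand $a_s=\sum_{U\subseteq[k-1]}a_{s,U}$, where slot $j$ receives the noise $P_{s,j}N_sg_j$ if $j\in U$, and the signal $P_{s,j}x$ otherwise. It suffices to show that $\sum_s\mathbb E\|a_{s,U}\|^2/\lambda_s\le C$ for each $U$.

Let $\xi_s$ be independent random signs, and put $x^\xi=\sum_s\xi_s\Pi_{K_s}x$. This vector is $1$-subgaussian because the sets $K_s$ are disjoint.

**The term without noise.** Let $h=\prod_{j\le k-2}\langle\Pi_{J_j}x,w\rangle$. Every unit $\theta$ in the range of $\Pi_{\ge s}$ has $\tilde{\mathbb E}|\langle\theta,w\rangle|^2\le2\lambda_s$. By Cauchy–Schwarz,
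$$\|a_{s,\emptyset}\|^2\le2\lambda_s\,\tilde{\mathbb E}|h\langle\Pi_{K_s}x,w\rangle|^2.$$
Summing over $s$ and using Lemma 4.3,
$$\sum_s\frac{\mathbb E\|a_{s,\emptyset}\|^2}{\lambda_s}\le2\,\mathbb E\tilde{\mathbb E}|h\langle x^\xi,w\rangle|^2\le C.$$

**The terms with noise.** Let $U\ne\emptyset$ and $j^*=\max U$. For matrices $B,B'$ and a standard Gaussian $g$, we have $\mathbb E\|BB'g\|^2\le\|B'\|^2\,\mathbb E\|Bg\|^2$. Also $\|N_s\|^2\le1/p$. So in each slot $j\in U\setminus\{j^*\}$ we may replace the noise by $g_j$, at the cost of a factor $1/p$.

After these replacements, let $E_s$ be the matrix obtained from $W$ by leaving slots $j^*$ and $k$ open. Let $\mathcal J_s\subseteq\{0,\dots,s\}$ be the set of scales in $P_{s,j^*}$. Averaging over $g_{j^*}$ gives
$$\frac{\mathbb E\|a_{s,U}\|^2}{\lambda_s}\le p^{-|U|}\,\mathbb E\sum_{s'\in\mathcal J_s}\frac{\|\Pi_{\ge s}E_s\Pi_{s'}\|_F^2}{\lambda_{s'}}.\tag{3}$$
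An entry $(a,b)$ of the block $\Pi_{\ge s}E_s\Pi_{s'}$ has $\nu_a+\nu_b\le2\lambda_{s'}$. Its weight $1/\lambda_{s'}$ is therefore at most twice its weight in $\|E_s\|_\Sigma^2$. There are two cases.

- If $j^*=k-1$, then $E_s=E$ does not depend on $s$, and the sets $\mathcal J_s=K_s$ are disjoint. The sum of (3) over $s$ is at most $2p^{-k}\,\mathbb E\|E\|_\Sigma^2$.
- If $j^*<k-1$, then $E_s$ depends on $s$ only through the argument $\Pi_{K_s}x$, in which it is linear. Let $E$ be the same slice with $x^\xi$ in that slot. The sum of (3) over $s$ is at most $2p^{-k}\sum_s\mathbb E\|E_s\|_\Sigma^2=2p^{-k}\,\mathbb E\|E\|_\Sigma^2$.

In both cases $E$ is a slice of $W$ at $2$-subgaussian arguments. By Lemma 4.4, the total is at most $Cp^{-k}\eta^{2/3}=C$. ∎

### 4.3 Proof of Theorem 4.1

Put $H_k(x)=\tilde{\mathbb E}\langle x,w\rangle^k=W(x,\dots,x)$. We first prove that
$$\mathbb E|H_k(x)|\le C\eta^{1/(18k)}.\tag{4}$$
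The function $|H_k|$ is even, so for this purpose we may assume that $x$ is symmetric.

Let $\delta=\eta^{1/(9k)}$, and call $\operatorname{tr}(\Pi_J\Sigma)$ the *mass* of a set $J$ of scales. Partition the scales, up to the last nonempty one, greedily into consecutive blocks. A block starts at the first unused scale and is extended as long as its mass stays at most $\delta$. Each block is then a single scale or has mass at most $\delta$. Two consecutive blocks have total mass greater than $\delta$, so there are at most $3/\delta$ blocks.

For a block $B$, write $t_B=\langle\Pi_Bx,w\rangle$, and let $t_{<B}$ be the sum of these terms over the earlier blocks. Telescoping gives
$$H_k(x)=\sum_B\sum_{j=1}^k\binom kj\,\tilde{\mathbb E}\big[t_{<B}^{\,k-j}\,t_B^{\,j}\big].$$
We bound the expected absolute value of each term. In the first three cases below, Lemma 4.5 gives the bound $C\eta^{1/(6k)}$.

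1. **$B=\{s\}$ is a single scale.** Take $\mathcal S=\{s\}$ and $R_s=\Pi_s$. The other $k-1$ arguments are projections onto scales at most $s$.
2. **$j=1$.** Take $\mathcal S=\{s\}$ with $s=\min B$, and $R_s=\Pi_B$. The other $k-1$ arguments are projections onto the scales before $B$.
3. **$j=2$.** Write $t_B^2=\sum_{s\in B}\langle\Pi_sx,w\rangle\langle R_sx,w\rangle$, where $R_s=\Pi_s+2\sum_{s'\in B,\,s'>s}\Pi_{s'}$. Take $\mathcal S=B$ and $K_s=\{s\}$, and let $J_1,\dots,J_{k-2}$ all be the set of scales before $B$.
4. **$j\ge3$ and $B$ has mass at most $\delta$.** Let $Z=\|\Pi_Bw\|^2$ and $c=\tilde{\mathbb E}Z\le2\delta$. By Cauchy–Schwarz and Lemmas 4.2 and 4.3,
$$\tilde{\mathbb E}Z^3=c^3+\tilde{\mathbb E}\big[(Z-c)(Z^2+cZ+c^2)\big]\le8\delta^3+C\eta.$$
Another application of Cauchy–Schwarz and Lemma 4.3 bounds the term by
$$C(\mathbb E\tilde{\mathbb E}|t_B|^6)^{1/2}\le C(\tilde{\mathbb E}Z^3)^{1/2}\le C(\delta^{3/2}+\eta^{1/2}).$$

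Summing over the blocks gives $\mathbb E|H_k(x)|\le C(\eta^{1/(6k)}/\delta+\delta^{1/2})$, which is (4).

To finish, let $\gamma'$ be an independent copy of $\gamma$, and put $z'=m+\gamma'$. For fixed $x$, the complex Gaussian $\langle x,\gamma'+i\gamma\rangle$ is rotation invariant, so all its positive powers have mean zero. Since $z+\gamma'+i\gamma=z'+w$, we obtain
$$\tilde{\mathbb E}\langle x,z\rangle^k=\sum_{j=0}^k\binom kj\Gamma_{k-j}(x)H_j(x),\qquad\text{where }\Gamma_j(x)=\mathbb E_{z'}\langle x,z'\rangle^j.$$
The term $j=0$ is the Gaussian moment, and $H_1=H_2=0$. For $j\ge3$, inequality (4) and Lemma 4.3 give
$$\mathbb E|\Gamma_{k-j}H_j|\le(\mathbb E|H_j|)^{1/2}(\mathbb EH_j^2)^{1/4}(\mathbb E\Gamma_{k-j}^4)^{1/4}\le C\eta^{1/(36k)}.\qquad∎$$

## 5 Reweighting pseudo-distributions to thin ones

Algorithm 1 finds a good solution. To certify that no better solution exists, we show that every pseudo-distribution of logarithmic degree splits into pieces, most of which are thin.

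**Lemma 5.1.** Every pseudo-distribution on $\mathcal V$ of degree $D+2T$ is a convex combination of reweightings of degree at least $D$. Those that are not $\eta$-thin have total weight at most $2\log(n+1)/(\eta^4T)$.

*Proof.* Suppose that the current pseudo-distribution is not $\eta$-thin. Choose $a=\langle A,\Psi\rangle$ with $\|A\|\le1$ and $\widetilde{\operatorname{Var}}\,a>\eta^2$. The polynomials $(1\pm a)/2$ sum to $1$. They are sums of squares modulo the constraints, since $1\pm a=\bar z^\top(\mathrm{Id}\pm A)\bar z$ on the sphere. Pass to the corresponding reweighting with probability $\pi_\pm=\tilde{\mathbb E}(1\pm a)/2$.

Let $\rho$ and $\rho_\pm$ be the values of $\tilde{\mathbb E}\Psi$ before and after this step. Then $\pi_\pm\langle A,\rho_\pm-\rho\rangle=\pm\frac12\widetilde{\operatorname{Var}}\,a$, so $\sum_\pm\pi_\pm\|\rho_\pm-\rho\|_1>\eta^2$. Write $S$ for von Neumann entropy and relative entropy. The quantum Pinsker inequality gives
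$$S(\rho)-\sum_\pm\pi_\pm S(\rho_\pm)=\sum_\pm\pi_\pm S(\rho_\pm\|\rho)\ge\frac12\sum_\pm\pi_\pm\|\rho_\pm-\rho\|_1^2\ge\frac{\eta^4}2.$$

Repeat until the pseudo-distribution is thin or $T$ steps have been made. The entropy lies in $[0,\log(n+1)]$, so the expected number of steps is at most $2\log(n+1)/\eta^4$. Markov's inequality completes the proof. ∎

**Theorem 5.2 (Sharp certificates).** For every $(k,M)$-objective $F$, the inequality $F\le\max_{\mathcal V}F+\varepsilon$ has an SoS proof of degree $O_{k,M,r,\varepsilon}(\log d)$ from the constraints of $\mathcal V$. In particular, this holds for $F(v)=\mathbb E\langle x,v\rangle^k$ whenever $x$ is $1$-subgaussian.

*Proof.* Choose $\eta$ with $C_0\eta^{1/(36k)}\le\varepsilon/3$. Then choose $T=O(\log n)$ so that the exceptional weight in Lemma 5.1 is at most $\varepsilon/(6C_0)$. By Lemma 3.2, the thin pieces have $\tilde{\mathbb E}F\le\max F+\varepsilon/3$, and the others have $\tilde{\mathbb E}F\le\max F+2C_0$. So every pseudo-distribution of degree $D+2T$ has $\tilde{\mathbb E}F\le\max F+2\varepsilon/3$. Apply Fact 2.1. ∎

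## 6 Proper agnostic learning

For $\Phi:\{\pm1\}^r\to\{\pm1\}$, let $\mathcal H_\Phi$ be the class of functions $h(x)=\Phi(\operatorname{sign}(Vx-b))$ with $V\in\mathcal V$ and $b\in\mathbb R^r$. Define the optimal *margin error*
$$\mathrm{opt}_\tau=\inf_{V,b}\Pr\Big[h(x)\ne y\ \text{ or }\ \min_i|\langle v_i,x\rangle-b_i|\le\tau\Big].$$
Say that $x$ is *$(\varepsilon,\tau)$-anti-concentrated* if $\Pr[|\langle v,x\rangle-b|\le\tau]\le\varepsilon$ for all unit $v$ and all $b\in\mathbb R$.

**Theorem 6.1.** Let $x$ be $\sigma$-subgaussian, with arbitrary labels $y\in\{\pm1\}$. Given $\Phi,\varepsilon,\tau,\sigma$, an algorithm using $d^{O_{\varepsilon,r,\sigma,\tau}(1)}$ samples and time outputs $h\in\mathcal H_\Phi$ such that, with probability at least $0.99$,
$$\Pr[h(x)\ne y]\le\mathrm{opt}_\tau+\varepsilon.$$
If $x$ is $(\varepsilon/r,\tau)$-anti-concentrated, the error is at most $\mathrm{opt}+2\varepsilon$.

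*Proof.* Let $R=\sigma\sqrt{\log(2r/\varepsilon)}$, so that $\Pr[\|Vx\|_\infty>R]\le\varepsilon$ for every $V\in\mathcal V$. Let $R'$ be the least multiple of $\tau$ that is at least $R+\tau$. For each $b'$ in the grid $(\tau\mathbb Z\cap[-R',R'])^r$, define
$$Z_y=\{t:\Phi(\operatorname{sign}(t-b'))\ne y\},\qquad f_y(t)=\max\{0,\,1-\tfrac2\tau\operatorname{dist}_\infty(t,Z_y)\},$$
with $f_y=0$ if $Z_y$ is empty. These functions are bounded and $(2/\tau)$-Lipschitz, and $\mathbb Ef_y(Vx)$ is at least the error of the hypothesis $(V,b')$.

For each $b'$, minimize $\mathbb Ef_y(Vx)$ to within $\varepsilon$ by applying Theorem 3.1 to $-f_y$. Repeat each run twice. Use fresh samples to select, among this constant number of hypotheses, one whose error is within $\varepsilon$ of the smallest.

To analyze this, fix any $(V,b)$. Obtain $b'$ by clamping $b$ to $[-R',R']^r$ and rounding to the grid. Consider an example that $(V,b)$ classifies correctly with margin greater than $\tau$, and that has $\|Vx\|_\infty\le R$. Every $t$ with $\|t-Vx\|_\infty\le\tau/2$ satisfies $\operatorname{sign}(t-b')=\operatorname{sign}(Vx-b)$. So $f_y(Vx)=0$ on this example.

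Hence some grid point has $\min_V\mathbb Ef_y(Vx)\le\mathrm{opt}_\tau+\varepsilon$, and the output has error at most $\mathrm{opt}_\tau+3\varepsilon$. Rescale $\varepsilon$. Under anti-concentration, a union bound gives $\mathrm{opt}_\tau\le\mathrm{opt}+\varepsilon$. ∎

Taking $\Phi$ to be the identity or a conjunction gives halfspaces or intersections of $r$ halfspaces. Enumerating all $\Phi$ gives arbitrary functions of $r$ halfspaces.

## 7 Networks, depth and distances

**Corollary 7.1.** For $\sigma$-subgaussian data, each of the following problems can be solved to additive error $\varepsilon$, with probability $0.99$, using samples and time polynomial in $d$ when all other parameters are fixed.

1. Find a ReLU network of a fixed architecture that minimizes the squared loss. Here the first-layer weight vectors have Euclidean norm at most $L$, and all other parameters and the labels lie in $[-L,L]$.
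2. For $(\varepsilon/4,\tau)$-anti-concentrated $x$, compute the Tukey depth $\inf_{\|v\|=1}\Pr[\langle x-x_0,v\rangle\ge0]$ of a given point $x_0$.
3. Compute the max-sliced distance $\sup_{\|v\|=1}W_1(\langle x,v\rangle,\langle x',v\rangle)$ between two distributions.

*Proof.* In each case we run Theorem 3.1 a constant number of times and estimate the values of the outputs from fresh samples.

(1) Write the network as $N_\omega(Vx)$ with $V\in\mathcal V$. The vector $\omega$ collects the first-layer norms and all remaining parameters, and lies in a bounded set of constant dimension. The loss $(N_\omega(t)-y)^2$ is tame in $t$ and $O(1+\|t\|^2)$-Lipschitz in $\omega$. Enumerate $\omega$ over a fine grid.

(2) Let $R=\sigma\sqrt{\log(2/\varepsilon)}$. If $\|x_0\|\ge R$, the direction of $x_0$ shows that the depth is at most $\varepsilon$. Otherwise $x-x_0$ is $O(\sigma+R)$-subgaussian. Minimize $\mathbb Ef(\langle x-x_0,v\rangle)$ for a $(1/\tau)$-Lipschitz $f$ with $\mathbf 1_{t\ge0}\le f(t)\le\mathbf 1_{t\ge-\tau}$.

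(3) By Kantorovich duality, the distance is the supremum of $\mathbb Eg(\langle x,v\rangle)-\mathbb Eg(\langle x',v\rangle)$ over unit $v$ and $1$-Lipschitz $g$ with $g(0)=0$. By the total boundedness in the proof of Lemma 2.5, it suffices to try a constant number of functions $g$. For each one, apply Theorem 3.1 to the equal mixture of the two distributions, with $y=\pm1$ recording the component and $f_y=2yg$. ∎

## References

- [ABL17] P. Awasthi, M.-F. Balcan, P. Long. The power of localization for efficiently learning linear separators with noise. *J. ACM*, 2017.
- [AK07] S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.
- [BH13] F. Brandão, A. Harrow. Quantum de Finetti theorems under local measurements with applications. STOC 2013.
- [BH15] F. Brandão, A. Harrow. Estimating operator norms using covering nets. arXiv:1509.05065.
- [BKKRV24] A. Bakshi, P. Kothari, G. Rajendran, M. Tulsiani, A. Vijayaraghavan. Efficient certificates of anti-concentration beyond Gaussians. arXiv:2405.15084.
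- [BKS14] B. Barak, J. Kelner, D. Steurer. Rounding sum-of-squares relaxations. STOC 2014.
- [BKS17] B. Barak, P. Kothari, D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. STOC 2017.
- [BLO23] S. Briend, G. Lugosi, R. I. Oliveira. On the quality of randomized approximations of Tukey's depth. arXiv:2309.05657.
- [BS00] S. Ben-David, H. U. Simon. Efficient learning of linear perceptrons. NIPS 2000.
- [CKKMS24] G. Chandrasekaran, A. Klivans, V. Kontonis, R. Meka, K. Stavropoulos. Smoothed analysis for learning concepts with low intrinsic dimension. arXiv:2407.00966.
- [DF84] P. Diaconis, D. Freedman. Asymptotics of graphical projection pursuit. *Ann. Statist.*, 1984.
- [DHPT24] I. Diakonikolas, S. Hopkins, A. Pensia, S. Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. arXiv:2410.21194.
- [DKKTZ21] I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, N. Zarifis. Agnostic proper learning of halfspaces under Gaussian marginals. arXiv:2102.05629.
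- [DKM26] I. Diakonikolas, D. Kane, M. Ma. Robust learning of multi-index models under logconcave distributions via weak partial learners. arXiv:2610.41961.
- [DKPZ21] I. Diakonikolas, D. Kane, T. Pittas, N. Zarifis. The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. COLT 2021.
- [FT74] J. Friedman, J. Tukey. A projection pursuit algorithm for exploratory data analysis. *IEEE Trans. Comput.*, 1974.
- [GKK23] A. Gollakota, A. Klivans, P. Kothari. A moment-matching approach to testable learning and a new characterization of Rademacher complexity. STOC 2023.
- [GLS81] M. Grötschel, L. Lovász, A. Schrijver. The ellipsoid method and its consequences in combinatorial optimization. *Combinatorica*, 1981.
- [GR06] V. Guruswami, P. Raghavendra. Hardness of learning halfspaces with noise. FOCS 2006.
- [JH16] C. Josz, D. Henrion. Strong duality in Lasserre's hierarchy for polynomial optimization. *Optim. Lett.*, 2016.
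- [KKMS08] A. Kalai, A. Klivans, Y. Mansour, R. Servedio. Agnostically learning halfspaces. *SIAM J. Comput.*, 2008.
- [KT00] J. Katz, L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
- [NRV13] A. Naor, O. Regev, T. Vidick. Efficient rounding for the noncommutative Grothendieck inequality. STOC 2013.
- [NSGK22] S. Nietert, R. Sadhu, Z. Goldfeld, K. Kato. Statistical, robustness, and computational guarantees for sliced Wasserstein distances. arXiv:2210.09160.
- [Sud78] V. N. Sudakov. Typical distributions of linear functionals in finite-dimensional spaces of high dimension. *Soviet Math. Dokl.*, 1978.
- [TV26] S. Tikhonov, A. Vasilyan. Proper agnostic learning of functions of halfspaces under Gaussian marginals. arXiv:2605.27594.
- [Zhe26] Z. Zheng. Proper agnostic learning of affine halfspaces under log-concave marginals. arXiv:2611.04344.
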